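# No blow-up in the planar Keller–Segel systems with logarithmic sensitivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that classical solutions of the fully parabolic Keller–Segel system with sensitivity $\chi/c$ in a smooth bounded planar domain are global and bounded for every $\chi>0$. No symmetry, convexity or smallness is assumed. The result holds both when the signal is produced and when it is consumed, and it persists under coupling to the Navier–Stokes equations. In the production case, $\chi/c$ may be replaced by any sensitivity that tends to zero at infinity.

## 1. Introduction

Let $\Omega\subset\mathbb R^2$ be a bounded domain with smooth boundary. It is a long-standing open problem whether classical solutions of the Neumann problem for

$$n_t=\Delta n-\chi\nabla\cdot\Big(\frac nc\nabla c\Big),\qquad c_t=\Delta c-c+n \tag{1.1}$$

are global for every $\chi>0$. We show that they are. More generally, for $\tau>0$, $\kappa\in\{0,1\}$ and $\Phi\in C^2(\overline\Omega)$, we consider

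$$\begin{aligned}
n_t+u\cdot\nabla n&=\Delta n-\nabla\cdot(nS(c)\nabla c),\\
\tau(c_t+u\cdot\nabla c)&=\Delta c+f(n,c),\\
u_t+\kappa(u\cdot\nabla)u&=\Delta u+\nabla\pi+n\nabla\Phi,\qquad \nabla\cdot u=0,
\end{aligned}\tag{1.2}$$

with $\partial_\nu n=\partial_\nu c=0$ and $u=0$ on $\partial\Omega$. Let $\mathcal A$ be the Stokes operator. The data satisfy

$$0\le n_0\in C(\overline\Omega),\quad n_0\not\equiv0,\qquad c_0\in W^{1,\infty}(\Omega),\quad \min c_0>0,\qquad u_0\in \operatorname{dom}(\mathcal A^\alpha) \tag{1.3}$$

for some $\alpha\in(\frac12,1)$. Taking $\Phi=0$ and $u_0=0$ gives the fluid-free system.

### Results

**Theorem 1.** Let $S\in C^2((0,\infty))$, and assume one of the following.

* **Production:** $f=n-c$, and $S(s)\to0$ as $s\to\infty$.
* **Consumption:** $f=-nc$, and $sS(s)$ stays bounded as $s\to0$.

Then for all data (1.3), system (1.2) has a global classical solution, and

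$$\sup_{t\ge1}\big(\|n(t)\|_\infty+\|c(t)\|_\infty+\|\nabla\log c(t)\|_\infty+\|u(t)\|_\infty\big)<\infty .$$

In particular, both cases include $S(c)=\chi/c$ for every $\chi>0$.

The decay of $S$ cannot be dropped in the production case, since blow-up occurs for constant $S$ [12].

Theorem 1 follows from an a priori estimate that uses only the size of the drift.

**Theorem 2.** Let $T\in(0,\infty]$. Let $n\ge0$, $c>0$ and $u$ belong to $C^{2,1}(\overline\Omega\times[0,T))$, with $n\not\equiv0$, and let $b\in C^{1,0}(\overline\Omega\times[0,T);\mathbb R^2)$. Suppose that

$$n_t+u\cdot\nabla n=\nabla\cdot(\nabla n-nb),\qquad \tau(c_t+u\cdot\nabla c)=\Delta c+f,\qquad\nabla\cdot u=0,$$

that $(\nabla n-nb)\cdot\nu=\partial_\nu c=0$ and $u=0$ on $\partial\Omega$, and that $\sup_{t<T}\|u(t)\|_4<\infty$. Assume one of the following.

* **(P)** $f=n-c$ and $|b|\le\sigma(c)|\nabla c|$, where $\sigma:(0,\infty)\to[0,\infty)$ is nonincreasing and tends to $0$.
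* **(C)** $f=-nc$ and $|b|\le\chi|\nabla c|/c$ for some $\chi>0$.

Then $n$, $c$ and $\nabla\log c$ are bounded on $\Omega\times(0,T)$.

Theorem 2 also applies to matrix-valued sensitivities. For example, it excludes blow-up of classical solutions of the planar consumption system with any bounded rotational sensitivity.

### Best previous results

To my knowledge, the state of the art in two dimensions was as follows.

* **System (1.1).** Global existence was proved for $\chi\le1$ [3, 17], and for radial data with $\chi<5/2$ [17]. Boundedness was proved for $\chi<1$ [7, 21], and for $\chi$ slightly above $1$ in convex domains [14]. Ahn, Kang and Lee [2] extended the nonradial existence range up to $2$. For arbitrary $\chi$, only generalized solutions were known [15].
* **Related production systems.** Fujie and Senba treated decaying sensitivities when the signal equation is elliptic [8], and parabolic systems with a sufficiently small time constant [9]. The recent fluid results [1, 25] also assume an elliptic signal equation. For the fully parabolic fluid system with $S=\chi/c$, classical solutions were known for $\chi<1$ [5], and generalized solutions of the Stokes version for all $\chi$ [6].
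* **Consumption.** With $S=\chi/c$ this is the original travelling-band model of Keller and Segel [13]. Classical solutions were known under smallness conditions, for example in [19]. For large data, generalized solutions were known [24], with eventual smoothness for small mass [4]. For general bounded rotational sensitivities, there were classical solutions for small $c_0$ [16] and generalized solutions for large data [23].

### The idea

Black, Lankeit and Mizukami [6], building on Lankeit and Winkler [15], use the concave coupled quantity $n^pc^q$ with small $p,q>0$, and its logarithmic form $\log n+\chi^2\log c$. These have a supersolution property however large $\chi$ is. The dissipation of $c$ pays for the cross-diffusion, the mass bounds the quantity from above, and the transport terms drop out. Used at a single scale, this gives only space-time integral bounds.

We use it at every scale. At density level $\lambda$, we couple $\log(1+n/\lambda)$ with $\log(1+w)$, where $w$ is the signal emitted during a time window of length at most of order $1/\lambda$. Inequalities (3.2) and (4.3) are the two halves of this coupling. We then choose the level and the time at which the gap between the mass and the concave quantity, suitably weighted, is largest. This gives a bound in $L^p$ for some $p>1$, uniformly in time, which is enough in two dimensions.

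## 2. Conventions and linear estimates

Sections 2–6 assume the setting of Theorem 2. Put

$$D=1/\tau,\qquad L=\partial_t+u\cdot\nabla-D\Delta,\qquad M=\int n,\qquad t_*=\min\{1,T/2\}.$$

The mass $M$ is conserved. Unmarked integrals are over $\Omega$, and $\overline F$ is the mean of $F$.

Constants $C$ may depend on the structural data, $M$, $\sup\|u\|_4$, $t_*$, and the solution on $[0,t_*]$. We often work on $[0,T']$ with $t_*<T'<T$. **Constants never depend on $T'$**, nor on the points and scales selected in a proof.

Let $P_{t,s}$ be the evolution family of $L$ with Neumann conditions. It preserves positivity, constants and integrals.

**Lemma 2.1.** Let $r=t-s>0$ and $1\le p\le q\le\infty$. Then, for some $\gamma>0$,

$$\|P_{t,s}F\|_q\le C(1+r^{1/q-1/p})\|F\|_p,\tag{2.1}$$

$$\|\nabla P_{t,s}F\|_\infty\le C(1+r^{-1/2-1/p})\|F\|_p,\tag{2.2}$$

$$\|P_{t,s}F-\overline F\|_\infty\le Ce^{-\gamma r}\|F\|_1\qquad(r\ge2),\tag{2.3}$$

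$$P_{t,s}\mathbf 1_{\{|x-x_0|>R\sqrt r\}}(x_0)\le Ce^{-R/4}\qquad(r\le1,\ R>0,\ x_0\in\overline\Omega).\tag{2.4}$$

*Proof.* The field $u$ drops out of the $L^2$ energy identity. Nash's argument, based on $\|F\|_2^2\le C\|F\|_{H^1}\|F\|_1$, therefore gives (2.1) for $(p,q)=(1,2)$. The adjoint equation has the same form, so duality and interpolation give (2.1). Poincaré's inequality gives exponential decay to the mean in $L^2$, which together with (2.1) gives (2.3).

The Neumann heat semigroup satisfies [20, Lemma 1.3]

$$\|\nabla e^{r\Delta}F\|_q\le Cr^{-1/2-1/p+1/q}\|F\|_p\qquad(1\le p\le q\le\infty).\tag{2.5}$$

Hence, for $t-s\le1$, the function $\varphi(t)=\|\nabla P_{t,s}F\|_\infty$ satisfies

$$\varphi(t)\le C(t-s)^{-1/2}\|F\|_\infty+C\int_s^t(t-t')^{-3/4}\|u(t')\|_4\,\varphi(t')\,dt'.$$

The singular Gronwall lemma [11, §7.1] gives (2.2) for $p=\infty$ and $r\le1$. Composing with (2.1) gives the general case.

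For (2.4), let $G(t')=P_{t',s}\mathbf 1_{\{|x-x_0|>R\sqrt r\}}$ and use the Davies weight $\phi=e^{-|x-x_0|/\sqrt r}$. By $H^1\subset L^4$ and Young's inequality,

$$\frac12\frac{d}{dt'}\|\phi G\|_2^2\le-D\|\nabla(\phi G)\|_2^2+\frac Dr\|\phi G\|_2^2+\frac{\|u\|_4}{\sqrt r}\|\phi G\|_4\|\phi G\|_2\le\frac Cr\|\phi G\|_2^2 .$$

Thus $\|\phi G(t)\|_2^2\le Cre^{-R}$. Also $0\le G\le1$ and $|\nabla G(t)|\le Cr^{-1/2}$. So $G(t)\ge G(x_0,t)/2$ within distance $C^{-1}G(x_0,t)\sqrt r$ of $x_0$. It follows that $rG(x_0,t)^4\le Cre^{-R}$. ∎

We also use Kato's inequality $LF_+\le\mathbf 1_{\{F>0\}}LF$. Each use is justified by replacing $F_+$ with $j(F)$, where $j$ is smooth and convex, $j=0$ on $(-\infty,0]$, and $j'\uparrow\mathbf 1_{(0,\infty)}$.

## 3. A non-concentration principle

The following scale-invariant condition requires no smallness:

> **(H)** There is $A\ge1$ such that, for all $t_0\in[t_*,T)$ and $0<\ell\le t_*/3$,
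> $$\int_{t_0-\ell}^{t_0}\!\int\Big(|b|^2-\frac A\ell\Big)_+\le A\ell .$$

**Proposition 3.1.** If (H) holds, then $\sup_{t<T}\|n(t)\|_p<\infty$ for some $p>1$.

The proof uses only the equation for $n$ and the following inequality.

**Lemma 3.2.** For every $R>0$ there is $\Gamma=\Gamma(R,\Omega)$ such that every $z\ge0$ with $\|z\|_{H^1}^2\le R$ satisfies

$$\int(e^z-1-z)\le\Gamma\int(1-e^{-z})^2 .$$

*Proof.* Ozawa's inequality [18] and an extension operator give

$$\|z\|_k\le C\sqrt k\,\|z\|_2^{2/k}\|z\|_{H^1}^{1-2/k}\qquad(k\ge2),$$

with $C$ independent of $k$. Summing the exponential series gives $\int(e^z-1-z)\le\Gamma_0\int z^2$, where $\Gamma_0=\Gamma_0(R,\Omega)$.

In particular $\int z^3\le6\Gamma_0\int z^2$. So the set $\{z>12\Gamma_0\}$ carries at most half of $\int z^2$. Since $z\le(1+z)(1-e^{-z})$, we obtain

$$\int z^2\le2(1+12\Gamma_0)^2\int(1-e^{-z})^2.\qquad∎$$

*Proof of Proposition 3.1.* For $\lambda>0$, put $z=\log(1+n/\lambda)$ and

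$$E_\lambda(t)=M-\lambda\int z=\lambda\int(e^z-1-z).$$

Then

$$0<E_\lambda\le\min\{M,\ \|n\|_2^2/(2\lambda)\}.\tag{3.1}$$

Note that $1-e^{-z}=n/(n+\lambda)$. Integration by parts gives

$$E_\lambda'=-\lambda\int|\nabla z|^2+\lambda\int(1-e^{-z})\,b\cdot\nabla z\le-\frac\lambda2\int|\nabla z|^2+\frac\lambda2\int(1-e^{-z})^2|b|^2 .\tag{3.2}$$

A direct computation also gives

$$E_{\lambda/2}-E_\lambda=-\frac\lambda2\int\log\Big(1-\frac{n^2}{(n+\lambda)^2}\Big)\ge\frac\lambda2\int(1-e^{-z})^2 .\tag{3.3}$$

Set

$$B=e^A(1+A/2),\qquad\Gamma=\Gamma(2B+2,\Omega),\qquad\theta=\frac1{(2\Gamma+1)B}\in(0,1).$$

By (3.1), $\lambda^\theta E_\lambda(t)$ attains its maximum over $(0,\infty)\times[0,T']$. Fix a maximum point $(\lambda,t_0)$. We claim that

$$t_0\le t_*\quad\text{or}\quad\lambda\le3M/t_*.\tag{3.4}$$

Suppose not. Put

$$\eta=E_\lambda(t_0),\qquad \ell=\theta\eta/\lambda\le t_*/3,\qquad y(t)=(1+\theta)\eta-E_\lambda(t).$$

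Maximality gives $E_{\lambda/2}(t)\le2^\theta\eta\le(1+\theta)\eta$ on $[0,T']$. Hence, by (3.3),

$$\frac\lambda2\int(1-e^{-z})^2\le y\quad\text{on }[0,T'],\qquad y(t_0)=\theta\eta.\tag{3.5}$$

By (3.2) and (3.5),

$$y'+\frac A\ell y\ge\frac\lambda2\int|\nabla z|^2-\frac\lambda2\int\Big(|b|^2-\frac A\ell\Big)_+ .$$

Multiply by $e^{A(t-t_0)/\ell}$, integrate up to $t_0$, and use (H). For every $t\in[t_0-\ell,t_0]$ this gives

$$y(t)+\frac\lambda2\int_t^{t_0}\!\!\int|\nabla z|^2\le e^A\Big(\theta\eta+\frac{A\lambda\ell}2\Big)=B\theta\eta=B\lambda\ell .$$

So at some time in this interval we have both $\int|\nabla z|^2\le2B$ and $y\le B\theta\eta$. Moreover $\int z^2\le2E_\lambda/\lambda\le2M/\lambda\le2$. At that time, Lemma 3.2 and (3.5) give $E_\lambda\le2\Gamma y$. Therefore

$$(1+\theta)\eta=E_\lambda+y\le(2\Gamma+1)B\theta\eta=\eta .$$

This contradiction proves (3.4).

By (3.1) and (3.4), the maximum is bounded independently of $T'$. Thus $E_\lambda(t)\le C\lambda^{-\theta}$ for all $\lambda>0$ and $t<T$. Since $E_\lambda\ge(1-\log2)\lambda\,|\{n>\lambda\}|$, we get $|\{n(t)>\lambda\}|\le C\lambda^{-1-\theta}$. Any $p\in(1,1+\theta)$ will do. ∎

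## 4. Signal production

Assume (P). Duhamel's formula reads

$$c(t)=e^{-Dt}P_{t,0}c(0)+D\int_0^te^{-D(t-r)}P_{t,r}n(r)\,dr.$$

By (2.3), there is $t_1$ such that $P_{t,r}n(r)\ge M/(2|\Omega|)$ whenever $t-r\ge t_1$. Using the first term for $t\le t_1+1$ and the second term afterwards, we obtain

$$\inf_{\Omega\times(0,T)}c>0.\tag{4.1}$$

For $s<t$, the signal remaining from before time $s$ is

$$c^s(t):=e^{-D(t-s)}P_{t,s}c(s)=e^{-Dt}P_{t,0}c(0)+D\int_0^se^{-D(t-r)}P_{t,r}n(r)\,dr .$$

By (2.1), (2.2) and mass conservation,

$$\|\nabla c^s(t)\|_\infty\le C(t-s)^{-1/2}\quad(t-s\le1),\qquad\|c^{t-t_*}(t)\|_\infty\le C\quad(t\ge t_*).\tag{4.2}$$

**Lemma 4.1.** If $|b|\le C|\nabla c|/(1+c)$, then (H) holds.

*Proof.* Let $s=t_0-2\ell$ and $w=c-c^s$. Then $0\le w\le c$, $w(s)=0$ and $Lw=D(n-w)$. Hence

$$\frac d{dt}\int\big(w-\log(1+w)\big)+D\int|\nabla\log(1+w)|^2=D\int\frac{w(n-w)}{1+w}\le DM.\tag{4.3}$$

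It follows that $\int_s^{t_0}\int|\nabla\log(1+w)|^2\le2M\ell$. On $[t_0-\ell,t_0]$, (4.2) gives $|b|^2\le C/\ell+C|\nabla\log(1+w)|^2$. ∎

By (4.1), this already proves (H) for $S=\chi/c$ with arbitrary $\chi$. For general $\sigma$, (H) follows from (4.1), Lemma 4.1 and the next lemma. Its proof localizes a weighted functional of the type used in [21].

**Lemma 4.2.** The function $c$ is bounded on $\Omega\times(0,T)$.

*Proof.* Fix $K\ge1$, to be chosen at the end. Constants $C$ in this proof do not depend on $K$. Let $W=c(x_0,t_0)$ be the maximum of $c$ on $\overline\Omega\times[0,T']$. We derive a contradiction when $W$ exceeds a threshold that depends on $K$ but not on $T'$. In particular, we may assume $t_0>t_*$.

*Step 1: choice of scale.* The value $c^{t_0-\ell}(x_0,t_0)$ is continuous in $\ell$. It equals $W$ at $\ell=0$ and is at most $C$ at $\ell=t_*$, by (4.2). So for large $W$ it equals $W-K$ at some $\ell\in(0,t_*)$. On $[t_0-\ell,t_0]$ define

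$$a=e^{D(t-t_0)}c^{t_0-\ell},\qquad w=e^{D(t-t_0)}c-a .$$

Then

$$La=0,\qquad 0\le Lw\le Dn,\qquad w\ge0,\qquad\|w\|_1\le DM\ell,\qquad a+w\le c\le W .$$

At $(x_0,t_0)$ we have $a=W-K$ and $w=K$. On $I=[t_0-\ell/2,t_0]$, (4.2) gives $|\nabla a|^2\le C/\ell$.

*Step 2: a bound for $n$ where $a$ is large.* For $\varepsilon\in(0,1)$, put

$$\xi=\Big(1-\frac{W-a}{3K}\Big)_+,\qquad v=\frac w{3K},\qquad\omega=\xi^6\big(1+\varepsilon(1-v)^2\big).$$

We have $0\le\xi\le1$, and $|\nabla\xi|^2\le C/\ell$ on $I$. On $\{\xi>0\}$ we have $0\le v\le1$ and $c>W-3K$. Take $W>3K$ so large that $3Ke^D\sigma(W-3K)\le\varepsilon$. Then on $\{\xi>0\}$,

$$|b|\le\varepsilon(|\nabla\xi|+|\nabla v|),\qquad L(\xi^6)\le0,\qquad L\big((1-v)^2\big)\le-2D|\nabla v|^2 .$$

Write $Q=\varepsilon^2\xi^6|\nabla v|^2+\xi^4|\nabla\xi|^2$. With $C_D$ depending only on $D$, it follows on this set that

$$\frac{|\nabla\omega|^2}\omega+\omega|b|^2\le C_DQ,\qquad L\omega\le-2D\varepsilon\xi^6|\nabla v|^2+C_DQ .$$

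Let $y=\int n^2\omega$. Since $\partial_\nu\omega=0$,

$$\begin{aligned}y'&=-2\int(\omega\nabla n+n\nabla\omega)\cdot(\nabla n-nb)-2D\int n\nabla n\cdot\nabla\omega+\int n^2L\omega\\
&\le-\int\omega|\nabla n|^2+\int_{\{\xi>0\}}n^2\Big(C_D\frac{|\nabla\omega|^2}\omega+C_D\,\omega|b|^2+L\omega\Big).\end{aligned}$$

Fix $\varepsilon=\varepsilon(D)$ so small that the terms containing $|\nabla v|^2$ have nonpositive sum. With $F=\xi^3n$, we obtain on $I$

$$y'\le-\int\xi^6|\nabla n|^2+\frac C\ell\int\xi^4n^2\le-\frac12\|F\|_{H^1}^2+\frac C\ell\int\xi^4n^2 .$$

Hölder's inequality and $\|F\|_4\le C\|F\|_{H^1}^{3/4}\|F\|_1^{1/4}$ give

$$\frac y2\le\int\xi^4n^2\le M^{2/3}\|F\|_4^{4/3}\le C\|F\|_{H^1}.$$

Thus $y'\le-y^2/C+C\ell^{-2}$ on $I$. By ODE comparison,

$$\|F\|_2^2\le y\le C/\ell\quad\text{on }[t_0-\ell/4,t_0].\tag{4.4}$$

*Step 3: conclusion.* Put $\delta=W-K-a$ and $\psi=w-2\delta^2/K$. Since $w\le K+\delta$, we have $\psi\le0$ wherever $\delta\ge K$. So $\psi>0$ implies $\xi>1/3$.

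Also $L\psi=Lw+4D|\nabla a|^2/K$. Hence $L\psi_+\le27DF+C/\ell$ on $I$. By (2.1) and (4.4),

$$K=\psi_+(x_0,t_0)\le\frac C\ell\|w(t_0-\ell/4)\|_1+C\int_{t_0-\ell/4}^{t_0}(t_0-r)^{-1/2}\|F(r)\|_2\,dr+C\le C_0,$$

where $C_0$ is independent of $K$ and $W$. Choosing $K=C_0+1$ gives the contradiction. ∎

## 5. Signal consumption

Assume (C), and put $h=-\log c$. Then

$$Lh=D(n-|\nabla h|^2),\qquad|b|\le\chi|\nabla h| .$$

By the maximum principle, $m(t)=\min h(\cdot,t)$ is nondecreasing. With $N_s(t)=D\int_s^tP_{t,r}n(r)\,dr$ we have

$$h(t)\le P_{t,s}h(s)+N_s(t).\tag{5.1}$$

For $s\le r<t\le s+1$, (2.1) gives

$$\|N_s(t)\|_1=DM(t-s),\qquad\|N_s(t)\|_2\le C\sqrt{t-s},\qquad\|P_{t,r}N_s(r)\|_\infty\le C\log\frac{t-s}{t-r}.\tag{5.2}$$

**Lemma 5.1.** $\sup_{t<T}\|h(t)-m(t)\|_1<\infty$.

*Proof.* Let $O=\overline h-m$. Since $\overline h{}'=D(M-\|\nabla h\|_2^2)/|\Omega|$, the function $O$ is bounded on $[0,2]\cap[0,T)$. For $t+2<T$, put $J=\int_t^{t+1}\|\nabla h\|_2^2$. The same identity gives

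$$O(t+2)\le O(t)+D(2M-J)/|\Omega| .$$

If $J\ge2M$, then $O(t+2)\le O(t)$.

Otherwise, choose $s\in[t,t+1]$ with $\|\nabla h(s)\|_2^2\le2M$. By (2.1) and the Moser–Trudinger inequality $\int e^{F-\overline F}\le Ce^{C\|\nabla F\|_2^2}$,

$$e^{-m(t+2)}=\|c(t+2)\|_\infty\le C\int e^{-h(s)}\le Ce^{-\overline h(s)}\le Ce^{-\overline h(t+2)} .$$

In both cases $O(t+2)\le\max\{O(t),C\}$. ∎

The next lemma is a lower bound complementing (5.1). Its proof is in the spirit of Moser's logarithmic estimate.

**Lemma 5.2.** For $0\le s<t<T$ with $t-s\le t_*$,

$$h(t)\ge P_{t,s}h(s)-C,\qquad\|\nabla P_{t,s}h(s)\|_\infty\le C(t-s)^{-1/2}.$$

*Proof.* Let

$$K=\max\big\{P_{t,s}h(s)(x)-h(x,t):\ x\in\overline\Omega,\ 0\le s\le t\le T',\ t-s\le t_*\big\}\ge0 .$$

Constants below do not depend on $K$.

*Step 1: a gradient bound.* We claim that, for $s<t$ in this range,

$$\|\nabla P_{t,s}h(s)\|_\infty\le C(1+K)(t-s)^{-1/2}.\tag{5.3}$$

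For $t\le t_*$, use (2.2) with $p=\infty$. For $t>t_*$, write $g_\ell=P_{t,t-\ell}h(t-\ell)$. If $t_*/2\le\ell\le t_*$, then Lemma 5.1 and (2.2) give $\|\nabla g_\ell\|_\infty\le C$. If $\ell\le t_*/2$, then

$$g_\ell-g_{2\ell}=P_{t,t-\ell}F,\qquad F=h(t-\ell)-P_{t-\ell,t-2\ell}h(t-2\ell).$$

Here $\|F_-\|_\infty\le K$ by definition, and $\|F_+\|_1\le DM\ell$ by (5.1). So (2.2) gives $\|\nabla(g_\ell-g_{2\ell})\|_\infty\le C(1+K)\ell^{-1/2}$. Dyadic summation proves (5.3).

It remains to bound $K$ independently of $T'$.

*Step 2: reductions.* Assume $K\ge2$. Let the maximum be attained at $(x_0,s_0,t_0)$, and put $\ell=t_0-s_0>0$. If $t_0\le t_*$, then $K\le C$. If $t_0>t_*$, use (5.1) starting from $s=t_0-t_*$, together with $h(t_0)\ge m(s)$, Lemma 5.1 and (5.2). This gives

$$K\le C+C\log(t_*/\ell).$$

This bounds $K$ when $K^2\ell\ge t_*$. We may therefore assume $K^2\ell<t_*<t_0$.

On $[s_1,t_0]$, where $s_1=t_0-K^2\ell$, put

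$$g(t)=P_{t,s_1}h(s_1),\qquad w=h-g+K .$$

Then

$$0\le w\le K+N_{s_1},\qquad Lw=D(n-|\nabla w+\nabla g|^2).\tag{5.4}$$

By (5.3), $|\nabla g|^2\le C/\ell$ on $[t_0-2\ell,t_0]$. By the choice of the maximum point and (5.2),

$$0\le w(x_0,t_0)=P_{t_0,s_0}w(s_0)(x_0)-K\le C\log K.\tag{5.5}$$

*Step 3: two lower bounds.* For $t\in I=[t_0-2\ell,t_0-\ell]$, let $\mu_t$ be the probability measure defined by $\int F\,d\mu_t=P_{t_0,t}F(x_0)$. Its density is at most $C/\ell$. From $Lw\le Dn$, (5.2) and (5.5),

$$\int w(t)\,d\mu_t\ge K-C.\tag{5.6}$$

On $[t_0-2\ell,t_0]$ we also have

$$Le^{-2w}=De^{-2w}\big(-2n+2|\nabla w+\nabla g|^2-4|\nabla w|^2\big)\le\frac C\ell e^{-2w}.$$

Comparison and (5.5) give a constant $C_1$ such that

$$\int e^{-2w(t)}\,d\mu_t\ge K^{-C_1}\qquad(t\in I).\tag{5.7}$$

*Step 4: an energy bound.* Let $\rho=K^{1/4}\sqrt\ell\le K^{-3/4}$ and $U=\Omega\cap B(x_0,\rho)$. Take a cutoff $0\le\zeta\le1$ supported in $B(x_0,2\rho)$, with $\zeta=1$ on $U$ and $|\nabla\zeta|\le C/\rho$. By (5.2) and (5.4),

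$$\|w\|_{L^2(\Omega\cap B(x_0,2\rho))}\le CK\rho,\qquad 0\le\int\zeta^2w\le CK\rho^2=CK^{3/2}\ell .$$

On $I$ we have $Lw\le Dn-\frac D2|\nabla w|^2+C/\ell$. Testing with $\zeta^2$ gives

$$\frac d{dt}\int\zeta^2w+\frac D4\int\zeta^2|\nabla w|^2\le DM+\frac{C\rho^2}\ell+C\int|\nabla\zeta|^2+\int w\,u\cdot\nabla\zeta^2\le CK .$$

Hence there is $t\in I$ with $\int_U|\nabla w(t)|^2\le CK^{3/2}$. Fix this $t$, and write $w=w(t)$ and $\mu=\mu_t$.

*Step 5: conclusion.* Let $K$ be large. Then $\rho$ is small, so $U$ is star-shaped with respect to a ball of radius comparable to $\rho$. The Sobolev–Poincaré inequality therefore holds on $U$ with uniform scaled constants. Writing $w_U$ for the Lebesgue mean over $U$, we get for every $k\ge2$

$$\int_U|w-w_U|^k\,d\mu\le C_k\frac{\rho^2}\ell\|\nabla w\|_{L^2(U)}^k\le C_kK^{1/2+3k/4}.\tag{5.8}$$

By (2.4), (5.2) and (5.4),

$$\mu(\Omega\setminus U)\le Ce^{-K^{1/4}/8},\qquad\int_{\Omega\setminus U}w\,d\mu\le C\log K .$$

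Together with (5.6) and the case $k=4$ of (5.8), this gives $w_U\ge K-CK^{7/8}\ge3K/4$. Now apply Chebyshev's inequality and (5.8) to the set $U\cap\{w<K/2\}$. We obtain

$$\int e^{-2w}\,d\mu\le e^{-K}+C_kK^{1/2-k/4}+Ce^{-K^{1/4}/8}.$$

For a fixed $k>4C_1+2$, this contradicts (5.7) once $K$ is large. Thus $K\le C$, and (5.3) completes the proof. ∎

**Lemma 5.3.** Condition (H) holds.

*Proof.* Let $s=t_0-3\ell$, $g(t)=P_{t,s}h(s)$ and $w=h-g$. Then $w(s)=0$ and $Lw=D(n-|\nabla h|^2)$. Integrating Kato's inequality gives

$$\int_s^{t_0}\!\!\int_{\{w>0\}}|\nabla h|^2\le3M\ell.\tag{5.9}$$

To treat the set $\{w\le0\}$, put $v=e^{-w}$ and $s'=t_0-2\ell$. On $[s',t_0]$, Lemma 5.2 gives $0<v\le C$ and $|\nabla g|^2\le C/\ell$. Moreover,

$$Lv+2D\nabla g\cdot\nabla v=D|\nabla g|^2v-Dnv .$$

Let $a$ solve the Neumann problem

$$La+2D\nabla g\cdot\nabla a=D|\nabla g|^2v,\qquad a(s')=v(s').$$

The maximum principle gives $|a|\le C$. By (2.2),

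$$\|\nabla a(t)\|_\infty\le C(t-s')^{-1/2}+C\int_{s'}^t(t-r)^{-1/2}\big(\ell^{-1}+\ell^{-1/2}\|\nabla a(r)\|_\infty\big)\,dr .$$

After rescaling time by $\ell$, the singular Gronwall lemma gives $|\nabla a|^2\le C/\ell$ on $[t_0-\ell,t_0]$.

The function $\psi=a-v$ is bounded by $C$, vanishes at time $s'$, and solves $L\psi+2D\nabla g\cdot\nabla\psi=Dnv$. Hence

$$\frac d{dt}\int\psi^2+D\int|\nabla\psi|^2\le C+\frac C\ell\int\psi^2 ,$$

and Gronwall's lemma gives $\int_{s'}^{t_0}\int|\nabla\psi|^2\le C\ell$.

Where $w\le0$ we have $|\nabla w|\le|\nabla v|$. So on that set, for $t\in[t_0-\ell,t_0]$,

$$|\nabla h|^2\le C/\ell+C|\nabla\psi|^2 .$$

Together with (5.9), this proves (H). ∎

## 6. Proof of Theorem 2

Condition (H) holds in both cases. By Proposition 3.1, $\sup_{t<T}\|n(t)\|_p\le C$ for some $p\in(1,2)$. Put $Z=1+\max_{[0,T']}\|n\|_\infty$. We claim that

$$\|\nabla\log c\|_\infty+\|b\|_\infty\le CZ^{1-p/2}\quad\text{on }[0,T'].\tag{6.1}$$

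Only times $t>t_*$ need an argument. Let $s=t-t_*$, so that $c(t)=P_{t,s}c(s)+D\int_s^tP_{t,r}f(r)\,dr$. Splitting at $r=Z^{-p}$ shows that

$$\int_0^1\min\{Zr^{-1/2},\,r^{-1/2-1/p}\}\,dr\le CZ^{1-p/2}.\tag{6.2}$$

In case (P), $c$ is bounded above and away from zero, and $|f|\le n+C$. So (2.2) and (6.2) give (6.1).

In case (C), $|f|\le\|c(s)\|_\infty\, n$ on $[s,t]$. The same argument gives

$$\|\nabla c(t)\|_\infty\le C\|c(s)\|_\infty Z^{1-p/2}.$$

Since $p>1$, (2.1) gives $\|N_s(t)\|_\infty\le C$. By (5.1) and Lemma 5.1, $h(t)\le m(s)+C$. This means $c(t)\ge C^{-1}\|c(s)\|_\infty$, and (6.1) follows.

If the maximum of $n$ on $\overline\Omega\times[0,T']$ is attained by time $t_*$, then $Z\le C$. Otherwise, apply Duhamel's formula for $n$ on an interval of length $r\le t_*$ ending at the time of the maximum. The dual form of (2.5) gives

$$Z\le\frac{C_2}r+Cr^{1/2}Z\max_{[0,T']}\|b\|_\infty+Cr^{1/4}Z\sup\|u\|_4 .$$

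If $Z$ is large, we may take $r=2C_2/Z$. Then (6.1) yields

$$Z/2\le CZ^{(3-p)/2}+CZ^{3/4}.$$

Both exponents are below $1$, so $Z$ is bounded independently of $T'$. Now (6.1) bounds $\nabla\log c$. Finally, $c$ is bounded by Lemma 4.2 in case (P), and by the maximum principle in case (C). ∎

## 7. Proof of Theorem 1

We use the standard local theory, obtained by the contraction argument of [22, Lemma 2.1]. A singularity of $S$ at $0$ is handled by truncation; compare [5, 14]. It gives a classical solution on a maximal interval $[0,T)$, with $n\ge0$, $c>0$, and

$$n,c,u\in C(\overline\Omega\times[0,T))\cap C^{2,1}(\overline\Omega\times(0,T)).$$

If $T<\infty$, then

$$\|n\|_\infty+\|c\|_{W^{1,\infty}}+\|1/c\|_\infty+\|\mathcal A^\alpha u\|_2\quad\text{is unbounded as }t\uparrow T.\tag{7.1}$$

After a small shift in time, the solution has the regularity required in Theorem 2. It remains to control the fluid.

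**Lemma 7.1.** $\sup_{t<T}\|u(t)\|_4<\infty$.

*Proof.* Let $\Pi$ be the Helmholtz projection. The Stokes semigroup is bounded and analytic on $L^q_\sigma$ for $1<q<\infty$, and its generator has domain contained in $W^{2,q}$ [10]. We use

$$\|e^{-t\mathcal A}\Pi F\|_4\le C(1+t^{-3/4})\|F\|_1,\qquad\|e^{-t\mathcal A}\Pi\nabla\cdot F\|_4\le Ct^{-3/4}\|F\|_2 .\tag{7.2}$$

The first estimate follows by duality from analyticity and $\|G\|_\infty\le C\|G\|_{W^{2,4/3}}^{3/4}\|G\|_{4/3}^{1/4}$. The second follows from $\operatorname{dom}(\mathcal A^{1/4})\subset L^4$ and the $L^2$-boundedness of $\mathcal A^{-1/2}\Pi\nabla\cdot$.

For $\gamma\ge1$, let $u_1$ solve

$$\partial_tu_1+\mathcal Au_1+\gamma u_1=\Pi(n\nabla\Phi),\qquad u_1(0)=0.$$

By (7.2) and mass conservation, $\|u_1\|_4\le C\gamma^{-1/4}$. The remainder $u_2=u-u_1$ satisfies

$$\frac12\frac d{dt}\|u_2\|_2^2+\|\nabla u_2\|_2^2\le\gamma\|u_1\|_2\|u_2\|_2+\|u_1\|_4\big(\|u_1\|_4+C\|\nabla u_2\|_2\big)\|\nabla u_2\|_2 .$$

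Fixing $\gamma$ large gives $\frac d{dt}\|u_2\|_2^2+\|\nabla u_2\|_2^2\le C$. Put $\varphi=\|u\|_4$. The inequalities of Poincaré and Ladyzhenskaya then give

$$\|\varphi\|_{L^4(I)}\le C\quad\text{for every interval }I\subset[0,T)\text{ with }|I|\le1.\tag{7.3}$$

On such an interval $I=[s,s']$, (7.2) gives

$$\varphi(t)\le C(1+\varphi(s))+C\int_s^t(t-r)^{-3/4}\varphi(r)^2\,dr.\tag{7.4}$$

By the Hardy–Littlewood–Sobolev inequality, this convolution maps $L^3$ to $L^{12}$. Therefore

$$\|\varphi\|_{L^{12}(I)}\le C(1+\varphi(s))+C_3\|\varphi\|_{L^4(I)}\|\varphi\|_{L^{12}(I)} .$$

Suppose $C_3\|\varphi\|_{L^4(I)}\le\frac12$. Then the last term can be absorbed. Since $r^{-3/4}\in L^{6/5}(0,1)$, (7.4) gives $\sup_I\varphi\le C(1+\varphi(s))^2$.

By (7.3), each interval of length at most $1$ splits into a bounded number of intervals satisfying this smallness condition. Again by (7.3), each $t<T$ lies within one time unit after some $s\ge0$ with $\varphi(s)\le C$. The lemma follows. ∎

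Theorem 2 now applies with $b=S(c)\nabla c$. For production, take $\sigma(s)=\sup_{s'\ge s}|S(s')|$. For consumption, $c\le\max c_0$, and hence $|S(c)|\le\chi/c$ for some $\chi$. So $n$, $c$ and $\nabla\log c$ are bounded. The comparison principle then bounds $1/c$ on bounded time intervals.

Finally, fix $\beta\in(\max\{\alpha,\frac34\},1)$ and put $Y=\max_{[0,T']}\|\mathcal A^\beta u\|_2$. By Lemma 7.1 and interpolation,

$$\|(u\cdot\nabla)u\|_2\le C\|\nabla u\|_4\le C\|\mathcal A^{3/4}u\|_2\le CY^{3/(4\beta)}.$$

The function $t\mapsto\|\mathcal A^\beta e^{-t\mathcal A}\|_{2\to2}$ is integrable on $(0,\infty)$. Duhamel's formula therefore gives $Y\le C+CY^{3/(4\beta)}$, so $Y$ is bounded independently of $T'$. This bounds both $\|\mathcal A^\alpha u\|_2$ and $\|u\|_\infty$.

Thus (7.1) is impossible, so $T=\infty$, and all the asserted bounds hold. ∎
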